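\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathbf R\!\operatorname{Hom}}
\newcommand{\sEnd}{\underline{\operatorname{End}}}
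\newcommand{\lotimes}{\otimes^{\mathbf L}}

\title[Hilbert schemes of arbitrary elliptic surfaces]{Hilbert schemes of arbitrary elliptic surfaces: Poincar\'e sheaves and orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y\to C$ be any relatively minimal elliptic surface and $X\to C$ its Jacobian.
We show that the Hilbert scheme $Y^{[n]}$ is derived equivalent, over $C^{[n]}$, to an order on $X^{[n]}$.
The kernel is a maximal Cohen-Macaulay sheaf satisfying the theorem of the square.
The order is Azumaya exactly when $Y$ has no multiple fiber, and otherwise no Brauer class on $X^{[n]}$ can replace it.
For a surface with a section, we show that the Hilbert scheme is self-dual if and only if the surface is relatively minimal.
This removes all assumptions on the Kodaira fibers from theorems of Bai.
The main tool is an extension of the McKay correspondence of Bridgeland, King, Reid and Haiman to orders modelled on quantum planes at roots of unity.
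\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
All varieties are complex, and $D^b$ denotes the bounded derived category of coherent sheaves.
Modules over algebras are right modules unless we say otherwise.

An abelian scheme with a principal polarization has a group law, a Poincar\'e bundle inducing an autoequivalence of its derived category, and a theorem of the square relating the two.
One would like these three structures to survive when singular fibers appear.
They do for fine compactified Jacobians of reduced curves with planar singularities, by Arinkin \cite{arinkin} and Melo, Rapagnetta, and Viviani \cite{mrv}.

An elliptic surface $f:Y\to C$, always taken smooth and projective, gives a fibration
\[f^{[n]}:Y^{[n]}\to B:=C^{[n]}\]
with much worse fibers.
Bai \cite{bai} constructed all three structures on it when $f$ has a section and integral fibers.
When the fibers are integral but there is no section, he identified the dual as the Hilbert scheme of the Jacobian, twisted by a Brauer class.
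The sequel \cite{bai2} relates this kernel to Arinkin's for K3 surfaces, again with integral fibers.

We treat all Kodaira fibers, whether reducible, non-reduced or multiple.
Assume only that $f$ is relatively minimal.
Let $\pi:X\to C$ be its relatively minimal Jacobian surface, with zero section $s$.
If $f$ has a section then $Y=X$.
The first result supplies the group.

\begin{theorem}\label{t:group}
There is an open subscheme $G\subset X^{[n]}$ which is a smooth commutative group scheme over $B$ with unit $s^{[n]}$, and an action $\mu:G\times_BY^{[n]}\to Y^{[n]}$.
For $Y=X$, the action extends the group law.
\end{theorem}

We obtain $G$ as a Weil restriction in Section \ref{s:group}.
For surfaces with a section, we can then say exactly when autoduality holds.

\begin{theorem}\label{t:self}
There is a maximal Cohen-Macaulay sheaf $\cP_n$ on $X^{[n]}\times_BX^{[n]}$, symmetric in the two factors, which induces an autoequivalence of $D^b(X^{[n]})$.
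Its restriction $\cP_n^\circ$ to $G\times_BX^{[n]}$ is a line bundle, and
\[(\mu\times\id)^*\cP_n\cong\pr_{13}^*\cP_n^\circ\otimes\pr_{23}^*\cP_n.\]
Conversely, if an elliptic surface $S\to C$ is not relatively minimal, then no complex on $S^{[n]}\times_BS^{[n]}$ that is nonzero at the generic point induces an autoequivalence.
\end{theorem}

For integral fibers $\cP_n$ is the sheaf of \cite{bai}, whose construction goes back to Groechenig \cite{groechenig} and Ploog \cite{ploog}.

Multiple fibers change the nature of the dual, and they account for most of this paper.
By an \emph{order} we mean a torsion-free coherent sheaf of algebras whose generic fiber is central simple.
Here is the main theorem.

\begin{theorem}\label{t:main}
For every relatively minimal $Y\to C$ and every $n\ge1$, there are a locally free order $\cA^{[n]}$ on $X^{[n]}$ and a maximal Cohen-Macaulay sheaf $\cQ_n$ of $\cA^{[n]}$-modules on $Y^{[n]}\times_BX^{[n]}$ such that:
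\begin{enumerate}
\item The sheaf $\cQ_n$ induces an equivalence $D^b(Y^{[n]})\cong D^b(X^{[n]},\cA^{[n]})$.
\item On $G\times_BY^{[n]}\times_BX^{[n]}$ there is an $\cA^{[n]}$-linear isomorphism
\[(\mu\times\id)^*\cQ_n\cong\pr_{13}^*\cP_n^\circ\otimes\pr_{23}^*\cQ_n.\]
\item If $Y$ has no multiple fiber, then $\cA^{[n]}$ is an Azumaya algebra.
\end{enumerate}
If $Y$ has a multiple fiber, then for no $\alpha\in\operatorname{Br}(X^{[n]})$ is there an equivalence $D^b(Y^{[n]})\cong D^b(X^{[n]},\alpha)$ with kernel on the fiber product over $B$.
\end{theorem}

For example, the Hilbert schemes of an Enriques surface are derived equivalent to orders on the Hilbert schemes of a rational elliptic surface.

The case $n=1$ is proved in Section \ref{s:surface}.
It extends twisted equivalences of the kind studied by C\u ald\u araru \cite{caldararu} and Donagi and Pantev \cite{dp}.
The resulting order on $X$ has two local models.
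For a primitive $m$-th root of unity $\zeta$, put
\[A_\zeta=\CC\langle u,v\rangle/(vu-\zeta uv),\qquad A'_m=\CC[x,v]\rtimes\mu_m,\]
where $\mu_m$ fixes $x$ and scales $v$.
Both are orders over $\CC[x,y]$, with $y=v^m$, and with $x=u^m$ in the first case.
They are among the terminal orders of Chan and Ingalls \cite{ci}.

\begin{definition}
An order on a smooth surface is \emph{standard} if its completion at each closed point is, in suitable coordinates, a matrix algebra over the completion of some $A_\zeta$ or $A'_m$ at the origin.
\end{definition}

The case $m=1$ covers the Azumaya points.
The models are themselves standard: at a point with $x\neq0=y$, the elements $u/x^{1/m}$ and $v$ identify the completion of $A_\zeta$ with that of $A'_m$.

To pass from $n=1$ to all $n$, we need a McKay correspondence for ramified orders.
In Section \ref{s:order} we attach to a standard order $\cA$ an order $\cA^{[n]}$ on the Hilbert scheme, and in Section \ref{s:bkr} we prove the following.

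\begin{theorem}\label{t:mckay}
Let $\cA$ be a standard order on any smooth quasi-projective surface $X$, and let $\rho:X^{[n]}\to X^{(n)}$ be the Hilbert-Chow morphism.
Then $\cA^{[n]}$ is locally free, and
\[\mathbf R\rho_*:D^b(X^{[n]},\cA^{[n]})\to D^b(X^{(n)},\cA^{\boxtimes n}\rtimes S_n)\]
is an equivalence.
\end{theorem}

For $\cA=\cO_X$ this is the theorem of Haiman \cite{haiman1,haiman2} and Bridgeland, King, and Reid \cite{bkr}, which we use.
The Azumaya case is an \'etale twist of it; compare \cite{bh}.
The difficulty in the ramified case is local freeness.
We write down a triangular basis for the sections of the twists of $\cA^{[n]}$, indexed by affine permutations.
It gives depth $n+1$, just over half the dimension, and self-duality gives the rest.
Theorems \ref{t:self} and \ref{t:main} are deduced in Sections \ref{s:square} and \ref{s:obstructions}.

\section{The group scheme and its action}\label{s:group}
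We first recall the local structure of $Y$; see \cite[Chapters III and V]{bhpv}.
A \emph{neighborhood} of $c\in C$ is an \'etale map $U\to C$ with a single point over $c$.
We shrink neighborhoods freely, and assume that all other fibers over $U$ are smooth.

If $Y_c$ is not multiple, then $Y_U$ has a section, so $Y_U\cong X_U$.

If $Y_c=mF$ is multiple, then $F$ and $X_c$ have the same type $I_k$, with $k\ge0$.
Let $\tilde U\to U$ be the cover extracting an $m$-th root of a local parameter, and $\Gamma\cong\mu_m$ its Galois group.
The normalization $\tilde Y$ of $Y_{\tilde U}$ is an \'etale $\Gamma$-cover of $Y_U$.
It is relatively minimal over $\tilde U$, and its central fiber $\tilde F$ is a connected \'etale cover of $F$, reduced of type $I_{mk}$.
Choosing a section identifies $\tilde Y$ with the minimal resolution of $X_{\tilde U}$, which has an $A_{m-1}$ singularity at each of the $k$ nodes of $X_c$.

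The smooth locus of $\pi$ is the N\'eron model of the generic fiber, and it acts on $X$ \cite[\S10.2]{liu}.
Let $X^\circ$ be its identity component.
The generic action of $X^\circ$ on $Y$ extends over all of $C$.
This is clear at a non-multiple fiber.
At a multiple fiber, $X^\circ_{\tilde U}$ is the identity component of the N\'eron model of $\tilde Y$, and its action on $\tilde Y$ descends to $\tilde Y/\Gamma$.

The subschemes of length $l$ supported at a given point of a smooth surface form a variety of dimension $l-1$.
Hence $f^{[n]}$ has $n$-dimensional fibers and is flat.
In particular, $Y^{[n]}\times_BX^{[n]}$ is irreducible of dimension $3n$.
These facts do not use minimality.

\begin{proof}[Proof of Theorem \ref{t:group}]
Let $D\subset C\times B$ be the universal divisor.
For a $B$-scheme $T$ set
\[G(T)=\Hom_C(D_T,X^\circ).\]
This is a commutative group.
Taking graphs represents $G$ by the open set of $Z\in X^{[n]}$ such that $Z\subset X^\circ$ and $\pi|_Z$ is a closed immersion.
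It is smooth over $B$ by the infinitesimal criterion.

The universal subscheme in $Y\times Y^{[n]}$ is reduced, so it is contained in the pullback of $D$.
Thus every $Z\in Y^{[n]}(T)$ is a closed subscheme of $Y\times_CD_T$.
An element $g\in G(T)$ acts on $Y\times_CD_T$ by translation, and we let $\mu(g,Z)$ be the image of $Z$.
The morphism $\mu$ commutes with the maps to $B$, because its source is reduced and this holds on the dense open set where $Z$ is reduced.
The axioms of an action are now immediate.
If $Y=X$, then $g$ takes the graph of $g'$ to that of $g+g'$.
\end{proof}

\section{Duality for elliptic surfaces}\label{s:surface}
We begin with the surface $X$.
Let $\mathcal I$ be the ideal of the diagonal in $X\times_CX$, and put
\[\cP=\mathcal I\otimes\pr_1^*\cO(s)\otimes\pr_2^*\cO(s)\otimes\pr_C^*s^*\cO(-s).\]
This sheaf is symmetric, flat over both factors, and trivial on $s\times_CX$.
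It is maximal Cohen-Macaulay, since the diagonal is smooth of codimension one in a local complete intersection.
It is invertible wherever one of the two points is a smooth point of $\pi$.
Write $\cP^\circ$ for its restriction to $X^\circ\times_CX$.
In the next proposition $C$ need not be proper.

\begin{proposition}\label{p:section}
The sheaf $\cP$ induces an autoequivalence of $D^b(X)$.
On $X^\circ\times_CX\times_CX$ we have $(\mu\times\id)^*\cP\cong\pr_{13}^*\cP^\circ\otimes\pr_{23}^*\cP$.
\end{proposition}
\begin{proof}
By \cite[\S2]{hls}, the ideal of the relative diagonal induces an autoequivalence for any flat projective family of Gorenstein curves of arithmetic genus one with trivial dualizing sheaves.
This gives the first claim.

Let $F$ be a fiber and $L$ a line bundle of degree zero on each of its components.
For a divisor $0<F'<F$, Zariski's lemma gives $\chi(L|_{F'})=-F'^2/2>0$.
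So all nonzero proper quotients of $L$ have $\chi>0$, and all nonzero proper subsheaves have $\chi<0$.
This applies to $\cO_F$ too.
Let $\cF\subset L$ have colength one.
Then $H^0(\cF)=0$, so $h^1(\cF)=1$, and by duality there is a nonzero map $\cF\to\cO_F$, unique up to scalar.
It is injective.
Otherwise its image has $\chi\ge0$ and equals $\cO_F$, so that its kernel is a nonzero subsheaf of $L$ with finite support.

Now let $(g,g')$ be the tautological point over $T=X^\circ\times_CX$, and apply this to the fibers of $\cF=\mathcal I_{g'}\otimes\cO(s-g)$ on $X_T$.
By base change and duality, a twist of $\cF$ by a line bundle from $T$ has a fiberwise injective map to $\cO_{X_T}$.
It is therefore the ideal of a section.
That section is $g+g'$ generically, hence everywhere.
So the two sides of the second claim differ by a line bundle from $T$, and restricting the last factor to $s$ shows that it is trivial.
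\end{proof}

\begin{proposition}\label{p:surface}
There are a standard order $\cA$ on $X$ and a maximal Cohen-Macaulay sheaf $\cQ$ of $\cA$-modules on $Y\times_CX$ inducing an equivalence $D^b(Y)\cong D^b(X,\cA)$, together with an $\cA$-linear isomorphism
\[\epsilon:(\mu\times\id)^*\cQ\cong\pr_{13}^*\cP^\circ\otimes\pr_{23}^*\cQ\]
on $X^\circ\times_CY\times_CX$.
The order is Azumaya away from the fibers $X_c$ for which $Y_c$ is multiple.
\end{proposition}
\begin{proof}
Over the open set $C_0$ where $f$ is smooth, $Y$ is an $X$-torsor.
An \'etale local trivialization transports $\cP$ to $Y\times_CX$.
We call the result, or any twist of it by a line bundle from $X$, a Poincar\'e bundle.
Any two Poincar\'e bundles differ by such a twist.
Fix a line bundle $H$ on $Y$ that is sufficiently ample for the finitely many local kernels used in this proof, and set
\begin{equation}\label{e:pair}
\cW=\pr_{2*}(\cP\otimes\pr_1^*H),\qquad\cA=\sEnd(\cW),\qquad\cQ=\cP\otimes\pr_2^*\cW^\vee.
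\end{equation}
The pair $(\cA,\cQ)$ is unaffected by twists and by automorphisms of the Poincar\'e bundle, so it descends to $C_0$.
So does $\epsilon$, which is unique once we require it to be the identity along the unit section of $X^\circ$.

It suffices to extend $(\cA,\cQ,\epsilon)$ over a neighborhood $U$ of each remaining point $c$.
The extensions then glue, and all the assertions are \'etale local on $C$.
For the equivalence, this is because the unit and counit of adjunction commute with flat base change.
If $Y_c$ is not multiple, we use \eqref{e:pair} and Proposition \ref{p:section}.
So let $Y_c=mF$, with notation as in Section \ref{s:group}.
Products below are taken over $\tilde U$.

\emph{Step 1: a dual of $\tilde Y$.}
We construct a smooth orbifold $\cX$ with coarse space $X_{\tilde U}$, and a sheaf $\tilde\cP$ on $\tilde Y\times\cX$ that extends a Poincar\'e bundle and induces an equivalence.
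If $k=0$, take $\cX=X_{\tilde U}$ and a Poincar\'e bundle.

Let $k>0$.
Multiplication by $m$ is \'etale and surjective on the identity component.
Hence $\tilde Y$ has a section $a$ of order $m$ whose class in the component group $\ZZ/mk$ also has order $m$.
The groups $\langle a\rangle$ and $\Gamma$ act on the dual graph of $\tilde F$ through the same group of rotations.
The quotient $h:\tilde Y\to Y'=\tilde Y/\langle a\rangle$ is \'etale, and $Y'$ has a section and a central fiber of type $I_k$.
Let $\cP'$ and $\Phi'$ be the kernel and the equivalence of Proposition \ref{p:section} for $Y'$.

Write $h_*\cO=\bigoplus_{i=0}^{m-1}L^i$.
The line bundle $L$ is torsion, so it has degree zero on all components.
Since $\operatorname{Pic}^0_{Y'/\tilde U}=Y'^\circ$ \cite[\S9.5]{blr}, we have $L\cong\cP'|_{Y'\times b}$ for a section $b$ of $Y'^\circ$ of order $m$.
As $h^*L$ is trivial, Proposition \ref{p:section} shows that $(h\times\id)^*\cP'$ is invariant under the translation $t_b$ of the second factor.
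Normalizing the isomorphisms along the zero section of $\tilde Y$ makes them a linearization.
So the sheaf descends to a maximal Cohen-Macaulay sheaf $\tilde\cP$ on $\tilde Y\times\cX$, where $\cX=[Y'/\langle b\rangle]$.

Let $\varpi:Y'\to\cX$ be the quotient map.
The functor $D^b(\cX)\to D^b(\tilde Y)$ with kernel $\tilde\cP$ takes $\varpi_*M$ to $h^*\Phi'M$.
On morphisms it is the isomorphism
\begin{align*}
\RHom(\varpi_*M,\varpi_*N)&=\bigoplus_i\RHom(M,t_{ib*}N)\\
&\cong\bigoplus_i\RHom(\Phi'M,\Phi'N\otimes L^i)=\RHom(h^*\Phi'M,h^*\Phi'N).
\end{align*}
Every object on either side is a summand of one of these.
So $\tilde\cP$ induces an equivalence, and by transposition it does so in both directions.

Generically, $Y'\to Y'/\langle b\rangle$ is the isogeny dual to $h$.
This identifies $Y'/\langle b\rangle$ with $X_{\tilde U}$ away from the central fiber, in such a way that $\tilde\cP$ is a Poincar\'e bundle.
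The translation $t_b$ acts on the central fiber through a primitive $m$-th root of unity in $\mathbb G_m$.
So $\langle b\rangle$ acts freely away from the nodes, and with opposite weights at each node.
Thus $Y'/\langle b\rangle$ and $X_{\tilde U}$ both arise from the minimal model by contracting the components whose class in $\ZZ/mk$ is not divisible by $m$.
They are therefore equal.

Let $o\in X_c$ be a node.
The fiber $\cP'_o$ is the direct image of a line bundle on the partial normalization at the corresponding node of $Y'$.
Its pullback $\tilde\cP_o$ is then a sum of $m$ indecomposable sheaves, supported on $m$ chains in $\tilde F$ which $\Gamma$ permutes transitively.
We also have $\tilde\cP_o=\bigoplus_\chi\cF_\chi$, summed over the $m$ characters of the stabilizer of $o$.
Each $\cF_\chi$ is nonzero, being the image of a nonzero object under an equivalence.
So the $\cF_\chi$ are exactly these $m$ sheaves.

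For any $k\ge0$, apply \eqref{e:pair} to $\tilde\cP$ and push forward to the coarse space.
Call the result $(\tilde\cA,\tilde\cQ)$.
Every character of the stabilizer of $o$ occurs in $\cW_o$, so $\operatorname{Coh}(\cX)\cong\operatorname{Coh}(X_{\tilde U},\tilde\cA)$.
Thus $\tilde\cQ$ is a maximal Cohen-Macaulay sheaf inducing $D^b(\tilde Y)\cong D^b(X_{\tilde U},\tilde\cA)$.

\emph{Step 2: extending the Galois action and $\epsilon$.}
Away from the central fiber, $(\tilde\cA,\tilde\cQ)$ is pulled back from $C_0$, so it carries a $\Gamma$-action and the isomorphism $\epsilon$.
As the sheaves are maximal Cohen-Macaulay, it is enough to extend these over the complement $X'\subset X_{\tilde U}$ of the nodes.

For $\gamma\in\Gamma$, the line bundles $\tilde\cP$ and $\gamma^*\tilde\cP$ on the regular scheme $\tilde Y\times X'$ differ by a line bundle from $X'$ and a divisor in the central fiber.
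A point $o\in X'_c$ is fixed by $\Gamma$.
The multidegree of $\tilde\cP_o$ is $\Gamma$-invariant: this is trivial for $k=0$, and for $k>0$ it holds because $\tilde\cP_o$ is pulled back by $h$.
By Zariski's lemma the divisor is pulled back from $X'$.
Hence the $\Gamma$-action extends.

On the regular scheme $X^\circ_{\tilde U}\times\tilde Y\times X'$, the map $\epsilon$ comes from a rational isomorphism of line bundles whose divisor lies in the central fiber.
Since $X_c^\circ$ is connected, restriction to the unit section is injective on such divisors.
There $\epsilon$ is the identity, so the divisor is zero.

We set $\cA=\tilde\cA^\Gamma$ and $\cQ=\tilde\cQ^\Gamma$.
The sheaf $\cQ$ is the descent of $\tilde\cQ$ along the \'etale cover $\tilde Y\times X_{\tilde U}\to Y_U\times_UX_U$.
So it is maximal Cohen-Macaulay, and $\epsilon$ descends with it.

\emph{Step 3: the local form of $\cA$.}
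Let $o\in X_c$, and let $T$ be the complete local ring of a chart of $\cX$ at $o$.
It is a Galois extension of $\hat\cO_{X,o}$, with some group $\Sigma$ surjecting onto $\Gamma$.
Pulling back the $\Gamma$-action on the punctured spectrum gives an action of $\Sigma$ on $\End_T(\cW\otimes T)$, with invariants $\hat\cA_o$.
In characteristic zero this action can be linearized, so
\[\hat\cA_o\cong(T\otimes\End\cW_o)^\Sigma,\]
where $\cW_o$ is a projective representation of $\Sigma$.

Suppose $o$ is a smooth point of $X_c$.
Then $T=\CC[[x,v]]$ and $\Sigma=\Gamma$.
The line bundle $\tilde\cP_o\otimes H$ is invariant under the cyclic group $\Gamma$, so it descends to $F$.
By Riemann-Roch on $F$, its space of sections $\cW_o$ is a multiple of the regular representation.
Hence $\hat\cA_o$ is a matrix algebra over $T\rtimes\Gamma$, the completion of $A'_m$.

Suppose $o$ is a node.
Then $T=\CC[[u_0,v_0]]$ with $u_0^m=x$ and $v_0^m=y$, and $\Sigma=\mu_m^2$.
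The isotypic parts $\cW_{o,\chi}$ for $\ker(\Sigma\to\Gamma)$ are the simple left $\tilde\cA$-modules at $o$, and $\tilde\cQ\otimes_{\tilde\cA}\cW_{o,\chi}=\cF_\chi$.
By Step 1, $\Gamma$ permutes them transitively.
So the commutator pairing of the projective representation takes a primitive $m$-th root of unity as a value, and is nondegenerate.
It follows that $\End\cW_o=M_r(\CC)\otimes M_m(\CC)$, where $\Sigma$ acts trivially on the first factor and through the Heisenberg representation on the second.
Choose eigenvectors $e_1,e_2\in M_m(\CC)$ with $e_i^m=1$ and with characters inverse to those of $u_0,v_0$.
They commute up to a primitive $m$-th root of unity.
The elements $u=u_0e_1$ and $v=v_0e_2$ then exhibit $\hat\cA_o$ as a matrix algebra over a completed $A_\zeta$.

So $\cA$ is standard.
In both cases every $\Sigma$-eigenspace of $\End\cW_o$ contains a unit.
Hence taking invariants identifies $\Gamma$-equivariant $\tilde\cA$-modules with $\cA$-modules.
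The equivariant kernel $\tilde\cQ$ induces an equivalence of equivariant categories, since unit and counit can be tested after forgetting the action.
The composite
\[D^b(Y_U)=D^b_\Gamma(\tilde Y)\cong D^b_\Gamma(X_{\tilde U},\tilde\cA)=D^b(X_U,\cA)\]
has kernel $\cQ$.
\end{proof}

\section{An order on the Hilbert scheme}\label{s:order}
In this section and the next, $X$ is any smooth quasi-projective surface.
Let $I_X$ be the reduced fiber product of $X^{[n]}$ and $X^n$ over $X^{(n)}$, with projections $q:I_X\to X^{[n]}$ and $p:I_X\to X^n$.
Put $P=q_*\cO$.

\begin{theorem}[\cite{haiman1,haiman2,bkr}]\label{t:haiman}
The map $q$ is finite and flat, and $P^\vee$ is a twist of $P$ by a line bundle.
The functor $\mathbf Rp_*q^*$ is an equivalence onto the $S_n$-equivariant derived category of $X^n$.
Consequently $\mathbf R\rho_*\sEnd(P)=\cO_{X^n}\rtimes S_n$, and $\mathbf R\rho_*$ kills no nonzero complex of quasi-coherent $\sEnd(P)$-modules.
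\end{theorem}

Let $\cA$ be a standard order, with Azumaya locus $X_0$.
We regard $\Lambda=\cA^{\boxtimes n}\rtimes S_n$ as a reflexive order on $X^{(n)}$, with generic fiber $\Lambda_K$.
For $n=1$ set $\cA^{[1]}=\cA$.
Let $n\ge2$, and let $E\subset X^{[n]}$ be the exceptional divisor of $\rho$.

If $\cA=\sEnd(V)$, then $\Lambda$ acts on the left on the vector bundle $P_V=q_*p^*V^{\boxtimes n}$.
The map $\rho^*\Lambda\to\sEnd(P_V)$ is an isomorphism off $E$, so $\sEnd(P_V)$ is an order in $\Lambda_K$.
It does not depend on $V$, because $V$ is unique up to a line bundle and a line bundle is trivial near any finite set.
In general, split $\cA$ on an \'etale cover $X_1\to X_0$.
The subschemes of $X_1$ that embed in $X_0$ form an \'etale cover of $X_0^{[n]}$.
So the orders $\sEnd(P_V)$ descend to an Azumaya order on $X_0^{[n]}$.

\begin{definition}
The order $\cB=\cA^{[n]}$ is the reflexive order in $\Lambda_K$ which equals this Azumaya order on $X_0^{[n]}$ and equals $\Lambda$ off $E$.
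\end{definition}

These two open sets cover $X^{[n]}$ up to codimension two, so the definition makes sense.
By reflexivity, $\rho_*\cB=\Lambda$.

For the rest of this section, let $X=\mathbb A^2$ and $\cA=A_\zeta$, allowing $m=1$.
We will find a basis of $\Gamma(\cB(-dE))$ for $d\ge1$.
For $m=1$, modules of this kind are related to the homology of affine Springer fibers by Kivinen \cite{kivinen} and Boixeda Alvarez and Losev \cite{bal}, building on \cite{gkm}.
Our basis imitates the classes of the cells of those fibers.
We build it from the Demazure operators of \cite{kk}, arranged along a path as in Webster's description of Coulomb branches \cite{webster}.
The argument below is self-contained.

Put $R=\CC[u_1,\dots,u_n]$.
Let $W=\ZZ^n\rtimes S_n$ be the group of elements $v^\lambda\sigma$, and $W^+$ the subset where all $\lambda_i\ge0$.
Then
\[\Lambda=\bigoplus_{w\in W^+}Rw\subset R\rtimes W.\]
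The \emph{support} of $\sum b_ww$ is the set of $w$ with $b_w\ne0$.

The group $W$ acts on $R$ by conjugation, and on $\mathbb R^n$ by translations and permutations.
The element $r=v_i^kv_j^{-k}\sigma_{ij}$ is the reflection in the \emph{wall} $\xi_i-\xi_j=k$.
It acts on $R$ as a reflection with \emph{root} $\alpha=\zeta^ku_i-u_j$, and we call its wall an \emph{$\alpha$-wall}.
Set $\partial_r=\alpha^{-1}(1-r)$.
We identify proportional roots.
Thus the $\alpha$-walls are parallel, with $k$ running through a class modulo $m$.
Up to a scalar, the product of all roots is $\Delta=\prod_{i<j}(x_i-x_j)$.

Let $\mathfrak a$ be the alcove $\xi_1>\dots>\xi_n>\xi_1-1$.
Write $\ell_\alpha(w)$ for the number of $\alpha$-walls separating $\mathfrak a$ from $w\mathfrak a$.
The Bruhat order is generated by the relations $rw<w$, where the wall of $r$ separates $\mathfrak a$ from $w\mathfrak a$.
A \emph{lower set} is a subset of $W$ closed under going down.
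Let $\tau\in W$ be the element $\xi\mapsto(\xi_n+1,\xi_1,\dots,\xi_{n-1})$.
Then $v_1\cdots v_k\in\tau^kS_n$ for $0\le k\le n$, and $\tau^n=v_1\cdots v_n$.

\begin{lemma}\label{l:lower}
For all integers $k,l$, the set $\tau^kW^+\tau^l$ is a lower set.
\end{lemma}
\begin{proof}
Since $\tau\mathfrak a=\mathfrak a$, multiplication by $\tau$ on either side preserves the order.
If $rw<w$, the wall of $r$ weakly separates $0$ from $\lambda=w(0)$.
So $r$ replaces two coordinates of $\lambda$ by numbers lying between them.
Hence $w\in W^+$ implies $rw\in W^+$.
\end{proof}

Let $\eta$ be the generic point of $E$.
The function $\Delta^2$ is a uniformizer there.
Consider the two-sided ideal
\[M_d=(R\rtimes W)\cap\Delta^{2d}\cB_\eta\]
of $R\rtimes W$.
Then $\Gamma(\cB(-dE))$ consists of the elements of $M_d$ supported on $W^+$.

To describe $\cB_\eta$, split $A_\zeta$ over $\operatorname{Spec}\CC[u^{\pm1},y^{\pm1}]$, taking for $V$ the localization of $A_\zeta$ with $u,y$ acting on the right.
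Let $O\subset\CC(u_1,y_1,\dots,u_n,y_n)$ be the ring of functions having nonnegative order of vanishing along each diagonal $\{u_i=u_j,\ y_i=y_j\}$.
Near the generic point of such a diagonal, $p$ is its blow-up.
So the stalk of $P_V$ over $\eta$ is the lattice
\[\mathbb L=\bigoplus_{0\le\nu_i<m}v^\nu O\]
in the ring of fractions of $A_\zeta^{\otimes n}$.
Here $\Lambda_K$ acts by left multiplication and permutations, and $\cB_\eta$ is the set of elements preserving $\mathbb L$.

\begin{lemma}\label{l:demazure}
Every $\partial_r$ lies in $\cB_\eta$.
\end{lemma}
\begin{proof}
After conjugation, $r=\sigma_{12}$ and $\alpha=u_1-u_2$.
Apply $\partial_r$ to $v^\nu\phi$ with $\phi\in O$ and $0\le\nu_i<m$.
If $\nu_1\ne\nu_2$, then moving $\alpha^{-1}$ past $v^\nu$ or $v^{r\nu}$ turns it into a unit of $O$.
If $\nu_1=\nu_2$, we get a scalar multiple of $v^\nu(\phi-r\phi)/\alpha$.
This lies in $\mathbb L$, because $r$ acts trivially on the exceptional divisor over its diagonal.
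\end{proof}

Put
\[\delta_w=\prod_\alpha\alpha^{\max(2d-\ell_\alpha(w),\,0)}.\]

\begin{lemma}\label{l:divide}
If $w$ is maximal in the support of $b\in M_d$, then $\delta_w$ divides $b_w$.
\end{lemma}
\begin{proof}
Fix a reflection $r$ with root $\alpha=\zeta^ku_i-u_j$.
The reflections in the $\alpha$-walls generate the infinite dihedral group $D_\alpha=\langle z,r\rangle$, where $z=y_i/y_j$.
Write the part of $b$ supported on $D_\alpha w$ as $(a+a'r)w$, with $a,a'\in R[z^{\pm1}]$.
Let $J=(\alpha,z-1)$.
We claim that
\begin{equation}\label{e:gkm}
a+a'\in J^{2d},\qquad a,a'\in J^{2d-1}.
\end{equation}
This does not use maximality.
As $M_d$ is a two-sided ideal, we may assume $w=1$ and $r=\sigma_{12}$.
Choose $\nu\in\ZZ^n$ with $0=\nu_1=\nu_2\ll\nu_3\ll\dots\ll\nu_n$.
An element $w'$ of the finite support of $b$ satisfies $w'\nu\in\nu+\ZZ(m,-m,0,\dots,0)$ exactly when $w'\in D_\alpha$.
So for $\phi\in R$, the component of $b\cdot\phi v^\nu$ in $R[z^{\pm1}]v^\nu$ is $(a\phi+a'r(\phi))v^\nu$.
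Since $b\mathbb L\subset\mathbb L\Delta^{2d}$, this component lies in $v^\nu J^{2d}=J^{2d}v^\nu$.
Taking $\phi=1$ and $\phi=\alpha$ gives \eqref{e:gkm}.

Number the strips between consecutive $\alpha$-walls by $\ZZ$, with $\mathfrak a$ in strip $0$.
The coset $D_\alpha w$ has exactly one element $w_t$ whose alcove lies in strip $t$, and $\ell_\alpha(w_t)=|t|$.
If $|t'|=|t|+1$, the two elements differ by a reflection and $w_{t'}>w_t$.
So by maximality, only the $w_t$ with $|t|\le\ell:=\ell_\alpha(w)$ occur in $b$.
Thus $a$ involves at most $\ell+1$ consecutive powers of $z$, and $a'$ at most $\ell$.

Multiplying $a$ or $a'$ by a power of $z$ preserves \eqref{e:gkm}.
So we may take them to be polynomials in $z$ of degrees at most $\ell$ and $\ell-1$.
Expanding in powers of $z-1$, we see that $a+a'$ and $a'$ are divisible by $\alpha^{2d-\ell}$ when $\ell\le2d$.
So is $a$, and hence so is its coefficient $b_w$.
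\end{proof}

\begin{lemma}\label{l:exist}
For every $w\in W$ there is an element $\beta_w\in M_d$, supported on $\{w'\le w\}$, whose coefficient at $w$ is $\delta_w$.
\end{lemma}
\begin{proof}
Move a point $(\xi,\kappa)$ along a generic line segment from $w\mathfrak a\times\{0\}$ to $\mathfrak a\times\{2dm\}$.
Call the wall $\xi_i-\xi_j=k$ \emph{near} if $|\xi_i-\xi_j-k|<\kappa$.
Three kinds of events occur, one at a time: a wall becomes near, a wall ceases to be near, or $\xi$ crosses a wall.
Start with $\theta=w$.
When an $\alpha$-wall ceases to be near, replace $\theta$ by $\alpha\theta$.
When $\xi$ crosses the wall of $r$, replace $\theta$ by $\partial_r\theta$.
By Lemma \ref{l:demazure}, $\theta$ stays in $\cB_\eta$.
We show that at the end $\Delta^{2d}\theta$ is, up to a scalar, the required element.

\emph{The leading term.}
The walls crossed give a reduced word for $w$.
Expanding the operators $\partial_r$ produces its subwords.
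So $\theta$ is supported on $\{w'\le w\}$, and $w$ arises only by taking the term $\alpha^{-1}$ from each $\partial_r$.

Fix $\alpha$, and suppose that the corresponding $\xi_i-\xi_j$ moves from $t_0$ to $t_1$.
By symmetry assume $t_0\le t_1$.
The $\alpha$-walls crossed are the $\ell_\alpha(w)$ walls with $t_0<k<t_1$.
Those that cease to be near have $t_0<k<t_1-2dm$, and there are $\max(\ell_\alpha(w)-2d,0)$ of them.
Hence the coefficient of $w$ in $\Delta^{2d}\theta$ is a nonzero scalar times $\delta_w$.

\emph{The poles.}
The coefficients of $\theta$ have poles only along roots.
It remains to bound their orders by $2d$.
Put $L_\alpha=\bigoplus_{w'\in W}R_{(\alpha)}w'$, and define
\[
N_\alpha=\begin{cases}
\alpha^{-e}L_\alpha&\text{if $2e$ of the $\alpha$-walls are near},\\
\alpha^{-e}L_\alpha+\partial_r\alpha^{-e}L_\alpha&\text{if $2e+1$ of them are near},
\end{cases}
\]
where in the second case $r$ is the reflection in the middle one.
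This is a left $R_{(\alpha)}$-module, because $\phi\partial_r=\partial_r\,r(\phi)+(\phi-r(\phi))/\alpha$.
In the second case $N_\alpha$ lies between $\alpha^{-e}L_\alpha$ and $\alpha^{-e-1}L_\alpha$.

We claim that $\theta\in N_\alpha$ for all $\alpha$ at all times.
This is true at the start.
When an $\alpha$-wall becomes near, $N_\alpha$ grows.
When one ceases to be near, the new $N_\alpha$ contains $\alpha$ times the old one.
In both cases the modules for the other roots are unchanged.

Now suppose $\xi$ lies on the wall of $r$, with root $\alpha$.
The near $\alpha$-walls are symmetric about this wall, so their number is odd and it is the middle one.
As $\partial_r^2=0$, we get $\partial_rN_\alpha\subset N_\alpha$.
For a root $\alpha'\ne\alpha$, we have $rN_{r\alpha'}=N_{\alpha'}$ because $r$ fixes $\xi$.
So $\theta$ and $r\theta$ both lie in $N_{\alpha'}$.
Since $\alpha$ is a unit in $R_{(\alpha')}$, so does $\partial_r\theta$.
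This proves the claim.

At the end exactly $4d$ of the $\alpha$-walls are near, so $\theta\in\alpha^{-2d}L_\alpha$ for every $\alpha$.
\end{proof}

\begin{proposition}\label{p:basis}
For every lower set $\Omega\subset W$, the elements $\beta_w$ with $w\in\Omega$ form a left $R$-basis of the part of $M_d$ supported on $\Omega$.
\end{proposition}
\begin{proof}
They are independent by triangularity.
To see that they span, remove a maximal element of the support using Lemmas \ref{l:divide} and \ref{l:exist}, and repeat.
This terminates because a finite set generates a finite lower set.
\end{proof}

\section{The BKR equivalence for orders}\label{s:bkr}
We prove the following three statements for all standard orders, by induction on $n$:
\begin{enumerate}
\item[(a)] $\cB$ is locally free;
\item[(b)] $\mathbf R\rho_*$ kills no nonzero complex of quasi-coherent $\cB$-modules;
\item[(c)] $\mathbf R\rho_*\cB=\Lambda$.
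\end{enumerate}
By (b) and (c), the functors $\mathbf R\rho_*$ and $-\lotimes_\Lambda\cB$ are mutually inverse.
They preserve bounded coherent complexes, since $\rho$ is proper and $\Lambda$ locally has finite global dimension.
So Theorem \ref{t:mckay} will follow.

The case $n=1$ is trivial.
The statements are equivalent to their base changes to the completions of $X^{(n)}$ at all closed points $\sum n_io_i$.
After such a base change, $\Lambda$ and $\cB$ are matrix algebras over the outer tensor products of the corresponding algebras for the cycles $n_io_i$.
Replacing $\cA$ by $M_r(\cA)$ also replaces $\Lambda$ and $\cB$ by matrix algebras over them.
For $\cB$, both facts are checked in codimension one, where they follow from the corresponding decompositions of $P_V$.

So by induction and Theorem \ref{t:haiman}, it is enough to treat two orders on $\mathbb A^2$, first $A'_m$ and then $A_\zeta$.
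In each case we may assume (a)--(c) away from a closed set $\Xi\subset X^{(n)}$.
For $A'_m$, it consists of the cycles $no$ with $o$ on the line $y=0$.
For $A_\zeta$, it is the single cycle $n\cdot(0,0)$.

Set $\vartheta=\prod v_i$ in the first case and $\vartheta=\prod u_iv_i$ in the second.
This is a normal element of $\Lambda$.

\begin{lemma}\label{l:dual}
The reduced trace identifies $\cB^\vee$ with $\cB\vartheta^{1-m}$, and the dual of $\Lambda$ over $\cO_{X^{(n)}}$ with $\Lambda\vartheta^{1-m}$.
\end{lemma}
\begin{proof}
All of these sheaves are reflexive.
On $X_0^{[n]}$, the order $\cB$ is Azumaya and $\vartheta$ is a unit.
Off $E$ the statement reduces to $n=1$.
There, the trace of a monomial $u^iv^j$ vanishes unless $m$ divides $i$ and $j$.
Likewise the trace of $v^j\gamma$, for $\gamma\in\mu_m$, vanishes unless $m$ divides $j$ and $\gamma=1$.
The remaining monomials are central, and the claim follows.
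\end{proof}

\begin{lemma}\label{l:depth}
At every point $\mathfrak p$ of $\rho^{-1}(\Xi)$, closed or not, we have
\[\operatorname{depth}\cB_{\mathfrak p}\ge\min(n+1,\dim\cO_{\mathfrak p}).\]
\end{lemma}
\begin{proof}
The divisor $-E$ is ample.
So we may test regular sequences on the graded pieces, in degrees $d\ge1$, of any graded module representing a sheaf.

Consider $A_\zeta$.
The central element $y_1\cdots y_n$ equals $\tau^{mn}$.
By Proposition \ref{p:basis} and Lemma \ref{l:lower}, the quotient of $\Gamma(\cB(-dE))$ by it is free over $R$, with basis indexed by $W^+\setminus\tau^{mn}W^+$.
Hence $y_1\cdots y_n$, followed by the $n$ elementary symmetric functions of the $x_i$, is a regular sequence on $\cB_{\mathfrak p}$.

Consider $A'_m$.
It is the intersection of the algebras $\End_{\CC[x,y]}(V_j)$, where $V_j=v^j\CC[x,v]$ for $0\le j<m$.
Therefore
\[\cB=\bigcap_j\sEnd(P_{V_j}).\]
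Indeed, both sides are reflexive and agree where $y_1\cdots y_n\neq0$.
They also agree at the generic point of the remaining divisor, where the $n$ points are distinct and only one lies on $y=0$.

We have $P_{V_j}=\bigoplus_av^ay_{a,j}P$, where $a\in\{0,\dots,m-1\}^n$ and $y_{a,j}=\prod_{a_i<j}y_i$.
Writing $\cE=\sEnd(P)$, we get
\[\cB\cong\bigoplus_{a,b}\ \bigcap_jy_{a,j}\,\cE\,y_{b,j}^{-1}.\]
To study one summand, multiply it on both sides by permutations so that $a$ and $b$ are weakly increasing.
Now use the notation of Section \ref{s:order} with $\zeta=1$, for which the order on the Hilbert scheme is $\cE$.
The summand is $\bigcap_j\cE_j$, where $\cE_j=\tau^{k_j}\cE\tau^{-l_j}$ with $0\le k_j,l_j\le n$.
All the $\cE_j$ lie in $\cE'=\tau^{-n}\cE$.
Taking successive differences gives an exact sequence
\[0\to\bigcap_j\cE_j\to\bigoplus_j\cE_j\to(\cE')^{\oplus(m-1)}\to\mathcal C\to0,\]
whose two middle terms are vector bundles by Theorem \ref{t:haiman}.

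By Proposition \ref{p:basis} and Lemma \ref{l:lower}, the modules $\Gamma(\cE_j(-dE))$ and $\Gamma(\cE'(-dE))$ are spanned over $\CC[x_1,\dots,x_n]$ by subsets of one basis $\{\beta_w\}$.
On these modules the middle map is a direct sum, over $w$, of constant matrices.
So its cokernel is free over $\CC[x_1,\dots,x_n]$.
The power sums of degrees $2,\dots,n$ in the variables $x_i-\frac1n\sum_jx_j$ form a regular sequence and vanish on $\Xi$.
Hence $\operatorname{depth}\mathcal C_{\mathfrak p}\ge n-1$, and the depth lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of \textup{(a)}]
We use an argument of Hartshorne and Ogus \cite{ho}.
Suppose $\mathfrak p$ is a generic point of the locus where $\cB$ is not free, and let $e=\dim\cO_{\mathfrak p}\le2n$.
Then $\mathfrak p$ lies over $\Xi$.
By Lemma \ref{l:depth}, we have $e>n+1$ and $H^i_{\mathfrak p}(\cB_{\mathfrak p})=0$ for $i\le n$.

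The module $\cB_{\mathfrak p}$ is reflexive and locally free on the punctured spectrum.
So local duality makes $H^i_{\mathfrak p}(\cB_{\mathfrak p})$ dual to $H^{e+1-i}_{\mathfrak p}(\cB_{\mathfrak p}^\vee)$ for $2\le i\le e-1$.
If $n<i<e$, then $e+1-i\le n$, and $\cB^\vee\cong\cB$ by Lemma \ref{l:dual}.
So these groups vanish as well.
Thus $\cB_{\mathfrak p}$ has depth $e$ and is free, a contradiction.
\end{proof}

\begin{proof}[Proof of \textup{(b)} and \textup{(c)}]
We follow the method of \cite{bkr}.
The algebra $\Lambda$ is the crossed product of a finite group with a skew polynomial ring in $2n$ variables.
The Koszul complex gives it a projective bimodule resolution of length $2n$.
By (a), the complex $\cB\boxtimes^{\mathbf L}_\Lambda\cB$ on $X^{[n]}\times X^{[n]}$ therefore has Tor-amplitude $[-2n,0]$.
So does the pushforward $\iota_*\cB$ along the diagonal.

Let $\mathcal K$ be the cone of the multiplication map $\cB\boxtimes_\Lambda^{\mathbf L}\cB\to\iota_*\cB$.
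This map is surjective on $\mathcal H^0$, so $\mathcal K$ has Tor-amplitude $[-2n-1,-1]$.
As a kernel, $\mathcal K$ sends $\cF$ to the cone of the counit
\[\mathbf R\Gamma(\cF\otimes\cB)\lotimes_\Lambda\cB\to\cF\otimes\cB.\]
Taking $\cF$ to be a skyscraper sheaf, we see that $\mathcal K$ is supported on $\rho^{-1}(\Xi)\times_\Xi\rho^{-1}(\Xi)$.
This set has dimension at most $1+2(n-1)$, so its codimension is at least $2n+1$.
On a smooth variety, a complex of vector bundles of length $2n$ with such a support is exact.
Hence $\mathcal K=0$.
The objects $\cF\otimes\cB$ generate the quasi-coherent derived category of $\cB$, so the counit is always an isomorphism.
This proves (b).

Let $N$ be the cone of $\Lambda\to\mathbf R\Gamma(\cB)$.
Since the counit is an isomorphism, $N\lotimes_\Lambda\cB=0$.
By adjunction, $\RHom_\Lambda(N,\mathbf R\Gamma(\cB^\vee))=0$.
The variety $X^{(n)}$ is Gorenstein with trivial canonical sheaf.
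So by Lemma \ref{l:dual}, the canonical bimodule of $\Lambda$ is $\omega_\Lambda=\Lambda\vartheta^{1-m}$, and
\[\mathbf R\Gamma(\cB)\otimes_\Lambda\omega_\Lambda=\mathbf R\Gamma(\cB^\vee).\]
Thus the vanishing complex above is the Grothendieck dual, over $X^{(n)}$, of $\RHom_\Lambda(\mathbf R\Gamma(\cB),N)$.
In particular, the map $\mathbf R\Gamma(\cB)\to N$ is zero.
But it is surjective on cohomology, because $\Gamma(\cB)=\Lambda$.
So $N=0$, which proves (c) and Theorem \ref{t:mckay}.
\end{proof}

\section{Poincar\'e sheaves and theorem of the square}\label{s:square}
We return to the elliptic surfaces $Y$ and $X$.
Let $(\cA,\cQ,\epsilon)$ be any triple with the properties in Proposition \ref{p:surface}.
The kernel $\cQ^{\boxtimes n}$ induces an equivalence and is linearized by permutations.
As in \cite{ploog}, it therefore gives an equivalence $D^b_{S_n}(Y^n)\cong D^b(X^{(n)},\Lambda)$.
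By Theorems \ref{t:haiman} and \ref{t:mckay}, the composite
\[D^b(Y^{[n]})\xrightarrow{\mathbf Rp_*q^*}D^b_{S_n}(Y^n)\xrightarrow{\cQ^{\boxtimes n}}D^b(X^{(n)},\Lambda)\xrightarrow{-\lotimes_\Lambda\cB}D^b(X^{[n]},\cB)\]
is an equivalence.
Write $P_Y=q_*\cO_{I_Y}$.
The kernel of the composite, on $Y^{[n]}\times X^{[n]}$, is
\begin{equation}\label{e:kernel}
\cQ_n=\bigl(P_Y\lotimes_{\cO_{Y^n}}\cQ^{\boxtimes n}\lotimes_{\cA^{\boxtimes n}}\cB\bigr)^{S_n},
\end{equation}
where $S_n$ acts diagonally, and on $\cB$ by left multiplication.

\begin{proposition}\label{p:cm}
The complex $\cQ_n$ is a maximal Cohen-Macaulay sheaf on $Y^{[n]}\times_BX^{[n]}$.
\end{proposition}
\begin{proof}
An $\cA$-module that is locally free over $\cO_X$ is locally projective over $\cA$.
Indeed, it has finite projective dimension, and it has no higher Ext into $\cA^\vee$, which is locally free of rank one over $\cA$.

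The sheaf $\cQ$ is maximal Cohen-Macaulay, hence flat over $Y$.
Its fibers $\cQ_o$, for $o\in Y$, are pure one-dimensional sheaves on $X$.
By the preceding remark they locally have projective dimension one over $\cA$.
So $\cQ_o\lotimes_\cA S$ lies in degrees $[-1,0]$ for every simple left $\cA$-module $S$.

The derived fiber of $\cQ_n$ at $(Z,Z')$ is obtained from \eqref{e:kernel} by replacing the vector bundles $P_Y$ and $\cB$ by their fibers.
These are modules of finite length over $\cO_{Y^n}$ and $\cA^{\boxtimes n}$.
Their composition factors are outer tensor products of simple modules.
So the derived fiber lies in degrees $[-n,0]$, and $\cQ_n$ is locally a complex of vector bundles of length $n$.
Its support lies in $Y^{[n]}\times_BX^{[n]}$, which has codimension $n$.
By the acyclicity lemma, it is a Cohen-Macaulay sheaf of codimension $n$, in degree zero.

We may therefore compute \eqref{e:kernel} with underived tensor products.
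The two actions of $\cO_B$ on it agree, since they agree on $\cQ^{\boxtimes n}$.
So it is a sheaf on the fiber product.
\end{proof}

Evaluation at the $n$ points of a divisor gives an $S_n$-equivariant map $G\times_BC^n\to(X^\circ)^n$ over $C^n$.
Pull back $(\cP^\circ)^{\boxtimes n}$ by this map to an equivariant line bundle $\mathcal N$ on $G\times_BX^n$.
The stabilizer of a point only permutes identical one-dimensional tensor factors, so it acts trivially on the fiber.
Hence $\mathcal N$ descends to the quotient $G\times_BX^{(n)}$.
Let $\mathcal N_n$ be the pullback of the descended bundle to $G\times_BX^{[n]}$.
It depends only on $X$.

\begin{proposition}\label{p:square}
We have $(\mu\times\id)^*\cQ_n\cong\pr_{13}^*\mathcal N_n\otimes\pr_{23}^*\cQ_n$ as $\cB$-modules.
\end{proposition}
\begin{proof}
The group $G$ acts on $Y^n$ through the evaluation map, commuting with $S_n$.
Its action on $Y^{[n]}\times_BY^n$ preserves $I_Y$ set-theoretically.
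It does so scheme-theoretically as well, because $G\times_BI_Y$ is reduced.
Thus $p$ and $q$ are $G$-equivariant.

Pulling back $\epsilon^{\boxtimes n}$ gives an isomorphism
\[(\mu\times\id)^*\cQ^{\boxtimes n}\cong\pr_{13}^*\mathcal N\otimes\pr_{23}^*\cQ^{\boxtimes n}\]
on $G\times_BY^n\times_{C^n}X^n$, compatible with $S_n$ and $\cA^{\boxtimes n}$.
Apply to it the three underived operations in \eqref{e:kernel}, namely $p^*$, $q_*$ and $-\otimes_\Lambda\cB$, after the flat base change $G\to B$.
They commute with pullback by the action, since $p$ and $q$ are equivariant.
They commute with tensoring by $\mathcal N$, since it comes from $G\times_BX^{(n)}$.
\end{proof}

Now take $Y=X$ and $(\cA,\cQ)=(\cO_X,\cP)$, as Proposition \ref{p:section} allows.
Then $\cB=\sEnd(P)$ and $\cQ_n=\cP_n\otimes\pr_2^*P^\vee$, where
\[\cP_n=\bigl(P\otimes_{\cO_{X^n}}\cP^{\boxtimes n}\otimes_{\cO_{X^n}}P\bigr)^{S_n}.\]
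This sheaf is symmetric.
By Morita equivalence, it is maximal Cohen-Macaulay, induces an autoequivalence, and satisfies the identity of Proposition \ref{p:square}.

\begin{lemma}\label{l:unit}
The restriction of $\cP_n$ to $G\times_BX^{[n]}$ is $\mathcal N_n$.
\end{lemma}
\begin{proof}
The scheme $q^{-1}(s^{[n]}(B))$ is finite and flat over $B$ and generically reduced.
So it is reduced, and $p$ identifies it with $s(C)^n$.
The restriction of $\cP^{\boxtimes n}$ to $s(C)^n\times_{C^n}X^n$ is equivariantly trivial.
Hence $\cP_n$ restricts to $P^{S_n}=\cO$ on $s^{[n]}\times_BX^{[n]}$.
Now restrict the identity of Proposition \ref{p:square} to $G\times_Bs^{[n]}\times_BX^{[n]}$.
\end{proof}

Propositions \ref{p:cm} and \ref{p:square} and Lemma \ref{l:unit} prove the existence part of Theorem \ref{t:self}, and parts (1) and (2) of Theorem \ref{t:main}.
If $Y$ has no multiple fiber, then $\cA$ is Azumaya, hence so is $\cA^{[n]}$ by its definition.
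This is part (3).

\section{Two obstructions}\label{s:obstructions}
The two negative statements remain.
Both come from the fact that an equivalence commutes with Serre functors.

\begin{proof}[End of the proof of Theorem \ref{t:self}]
Let $\mathcal K$ be a complex on $S^{[n]}\times_BS^{[n]}$ that is nonzero at the generic point and induces an autoequivalence.
Its support is the whole fiber product, which is irreducible.
Write $\omega$ for the canonical bundle of $S^{[n]}$.
By uniqueness of Fourier-Mukai kernels, $\mathcal K\otimes\pr_1^*\omega\cong\mathcal K\otimes\pr_2^*\omega$ on $S^{[n]}\times S^{[n]}$.
Any smooth projective curve in the fiber product lies in the support of some cohomology sheaf of $\mathcal K$.
Restricting that sheaf and taking determinants shows that $\pr_1^*\omega$ and $\pr_2^*\omega$ have the same degree on the curve.

Suppose a fiber of $S\to C$ contains a $(-1)$-curve.
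Adding $n-1$ fixed distinct points outside that fiber embeds the curve in a fiber of $S^{[n]}\to B$.
Its product with a point of the same fiber is a curve on which the two degrees are $-1$ and $0$.
This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
The canonical bundle of $X$ is pulled back from $C$.
Since $\rho$ is crepant, that of $X^{[n]}$ is the pullback of a line bundle $\lambda$ on $B$.
An equivalence $D^b(Y^{[n]})\cong D^b(X^{[n]},\alpha)$ with kernel on the fiber product commutes both with Serre functors and with tensoring by $\lambda$.
Applying it to the structure sheaf gives $\omega_{Y^{[n]}}\cong(f^{[n]})^*\lambda$.

Let $mF$ be a multiple fiber.
Embed $F$ in a fiber of $f^{[n]}$ by adding $n-1$ fixed points, as before.
Restricting the last isomorphism shows that $\omega_Y|_F$ is trivial.
But by adjunction this is $\cO_F(-F)$, which has order $m>1$ \cite[III.8.3]{bhpv}.
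\end{proof}

\end{document}
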